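\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{Thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\Ot{\mathcal{O}^{\mathrm{top}}}
\def\EE{\mathrm{E}}
\def\lra{\longrightarrow}
\def\hat#1{\widehat{#1}}
\def\tilde#1{\widetilde{#1}}
\def\bar#1{\overline{#1}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\Ext}{Ext}
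\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[$E_\infty$ structures on connective higher real $K$-theories]
{Reflection groups and $E_\infty$ structures on connective
higher real $K$-theories of heights four and six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The curves $y^{p-1}=x^p+a_1x^{p-1}+\dots+a_p$ define a Hopf algebroid whose
cohomology, for $p=3$, is the Adams-Novikov $\EE_2$-term of $tmf$. For $p=5$
and $p=7$ we realize this Hopf algebroid by a connective $E_\infty$ ring
spectrum $eo_{p-1}$, which maps to the higher real $K$-theory $EO_{p-1}$. In
particular the conjectural spectrum $eo_4$ studied by Hill exists. The proof
constructs a sheaf of $E_\infty$ ring spectra on a proper stack of such
curves and establishes a gap in the homotopy of its global sections.
\end{abstract}
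\maketitle

\section*{Introduction}

At height $n=p-1$ the Morava stabilizer group has a finite subgroup $G$ of
order $pn^2$. The homotopy fixed points $EO_n=E_n^{hG}$ of the Lubin-Tate
spectrum form the higher real $K$-theory of Hopkins and Miller. For
calculations one wants a connective model of finite type, related to $EO_n$ as
$tmf$ is related to $EO_2$ at the prime $3$. We will construct such models, with
$E_\infty$ multiplications, at the primes $5$ and $7$.

The algebraic shape of the expected model goes back to Gorbounov, Hopkins and
Mahowald, see~\cite{GM,Hill}. The Jacobian of the curve
\[
y^{n}=f(x),\qquad f(x)=x^p+a_1x^{p-1}+\dots+a_p,
\]
has a one-dimensional formal summand. The substitutions $x\mapsto x+r$ give a
Hopf algebroid
\[
A=\Z_{(p)}[a_1,\dots,a_p],\qquad \Gamma=A[r],\qquad |a_i|=2ni,\quad |r|=2n,
\]
and the problem is to find a ring spectrum $eo_n$ that realizes it. For $p=3$
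the answer is $tmf_{(3)}$. For $p=5$, Hill~\cite{Hill} calculated
$\Ext_\Gamma(A,A)$ and the homotopy groups which $eo_4$ would have if it
existed. Our main result is

\begin{Thm}
Let $p=5$ or $p=7$, and let $n=p-1$. There is a connective $p$-local
$E_\infty$ ring spectrum $eo_n$ with the following properties.
\begin{enumerate}
\item[(a)]
As a comodule algebra, $MU_*eo_n$ is the ring classifying a curve $y^n=f(x)$
together with a coordinate on its formal group. The Adams-Novikov
$\EE_2$-term of $eo_n$ is $\Ext_\Gamma(A,A)$.
\item[(b)]
There is a $p$-local complex $Y$ with $p$ cells for which
$\pi_*(eo_n\wedge Y)\cong\Z_{(p)}[a_1,\dots,a_n]$ as graded groups.
\item[(c)]
There is an $E_\infty$ map $eo_n\lra EO_n$.
\end{enumerate}
\end{Thm}

To our knowledge no realization of $(A,\Gamma)$ was available for any $p\geq5$.
The closest earlier results concern periodic theories. Gorbounov and
Mahowald~\cite{GM} identified the Lubin-Tate deformation inside this family of
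curves. Behrens and Hopkins~\cite{BH} showed that for $p\leq7$ the spectrum
$EO_n$ occurs as a summand of a $K(n)$-localized spectrum of topological
automorphic forms~\cite{BL}. Connective $E_\infty$ ring spectra of height two
were obtained from modular and Shimura curves in~\cite{LN,HL}. By contrast,
at the heights considered here $BP\langle n\rangle$ has no $E_\infty$
structure~\cite{Senger}.

Our height one and rational steps parallel the principle by which Baker and Richter~\cite{BR} treated
$K$-theory. Algebras which are ind-\'etale modulo powers of $p$ carry no
obstructions, the remaining rational problem is smooth, and a connective
theory is obtained from a periodic one at the end. Lurie's theorem expresses
the first part of this principle at all heights, but it applies to our family
only where the curve is smooth. Most of the work therefore concerns the
singular curves. Where fewer than $n$ roots of $f$ collide, we make the family
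formally \'etale by passing to a cover whose Galois group is a complex
reflection group of order prime to $p$. Where $n$ roots collide the height is
one, and we use an ind-\'etale Artin-Schreier tower. This leads to

\begin{Thm}
Let $p=5$ or $p=7$, and let $\cP$ be the stack of curves $y^n=f(x)$ for which
$f$ has at least two distinct roots. The $p$-adic completion of $\cP$ carries a
sheaf of even, weakly periodic $E_\infty$ ring spectra realizing its formal
group. The homotopy groups of the global sections vanish in degrees
$-pn^2\leq i<0$.
\end{Thm}

Several ideas come from earlier work. Our orbifold is modelled on the ball
quotients of Deligne and Mostow~\cite{DM,Mostow}, although we do not use their
uniformization theorem. Quotients of automorphic theories by groups of order
prime to $p$ appear in~\cite{HL}. The construction at height one adapts
Hopkins' presentation of $L_{K(1)}tmf$ in~\cite{Hopkins}, and the passage
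from a gap to the $MU$-homology follows Mathew's treatment of
$tmf$ in~\cite{Mathew}.

\subsection*{Notation and tools}
Throughout, $p$ is $5$ or $7$ and $n=p-1$. We define $m$ by
\begin{equation}\label{eqn:m}
\frac1m=\frac12-\frac1n,
\end{equation}
so that $m=4$ for $p=5$ and $m=3$ for $p=7$. For a stack over $\Z_p$, a hat
denotes $p$-adic completion and a subscript $0$ the special fibre. On a stack
smooth over $\Z_{(p)}$, $\Z_p$ or $\Z/p^k$, sections of vector bundles extend
uniquely across closed subsets of codimension at least two; we call this
Hartogs' principle. We rely on the following results.
\begin{itemize}
\item
\emph{\'Etale rigidity}~\cite{HP}. Let $K$ be an $E_\infty$ ring spectrum and
$Q_*$ a graded \'etale $\pi_*K$-algebra. There is an $E_\infty$ $K$-algebra with
homotopy $Q_*$. Its space of maps to any $E_\infty$ $K$-algebra $C$ is the
discrete set of $\pi_*K$-algebra maps $Q_*\to\pi_*C$.
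\item
\emph{Lurie's theorem}~\cite[theorem 8.1.4]{BL}, proved in~\cite{Lurie,Davies}.
Let $\cS$ be a separated Deligne-Mumford stack, smooth over $\Z_p$, and let $\G$
be a one-dimensional $p$-divisible group of constant height on $\hat\cS$.
Suppose that the Kodaira-Spencer map
$\omega_\G\otimes\omega_{\G^\vee}\to\Omega^1_{\cS_0}$ is an isomorphism, so that
$\G$ is a universal deformation at each closed point~\cite{Illusie}. Then
$\hat\cS$ carries an \'etale sheaf of $E_\infty$ ring spectra. Its value on an
affine $U$ is even and weakly periodic with $\pi_{2j}=\omega_\G^j(U)$, and its
formal group is naturally isomorphic to the identity component $\G^\circ$.
\item
\emph{Purity}~\cite{VZ}. Let $U$ be a smooth $\Z_p$-scheme, and let $U'$ be an
open subscheme containing the generic fibre and the generic points of $U_0$.
Every $p$-divisible group on $U'$ extends uniquely to $U$.
\item
\emph{The Hopkins-Miller calculation}~\cite{Nave,HMS}. Let $E$ be the height $n$
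Lubin-Tate spectrum over $\bar\F_p$, and let $G$ be a subgroup of order $pn^2$ of
the stabilizer group. Modulo transfers, which are permanent cycles in
filtration zero,
\[
H^*(G;E_*)=\bar\F_p[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2),
\]
with $\alpha$, $\beta$, $\Delta$ in bidegrees $(1,2n)$, $(2,2pn)$, $(0,2pn^2)$.
In the spectral sequence for $EO_n=E^{hG}$ the classes $\alpha$, $\beta$ and
$\Delta^{\pm p}$ are permanent cycles. Up to units the differentials are generated by
$d_{2n+1}\Delta=\alpha\beta^n$ and $d_{2n^2+1}(\alpha\Delta^n)=\beta^{n^2+1}$.
\end{itemize}

Sections~\ref{sec:refl} and~\ref{sec:K1} provide the local results needed at the
two kinds of singular curve. The technical core of the paper is
Theorem~\ref{thm:versal}.

\section{Discriminants of reflection groups}\label{sec:refl}

Fix $k$ with $2\leq k\leq p-2$ and write
$\phi=x^k+c_2x^{k-2}+\dots+c_k$. The next result is due to Orlik and
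Solomon~\cite{OS}; it is the case of type $A$ of their comparison of the
discriminants of Shephard groups and Coxeter groups.

\begin{thm}\label{thm:OS}
There is an irreducible complex reflection group $\Lambda$ of rank $k-1$ in
which each reflecting hyperplane has pointwise stabilizer of order $m$, with
the following property. There are basic invariants $c_2,\dots,c_k$, of degrees
$d_2,\dots,d_k$ proportional to $2,\dots,k$, such that $\disc\phi$ is a non-zero
scalar multiple of
\[
\varepsilon=\prod_\ell\ell^{\,m},
\]
where $\ell$ runs over equations of the reflecting hyperplanes.
\end{thm}

In the notation of Shephard and Todd the groups are as follows.
\[
\begin{array}{c|cc|cccc}
(p,k)&(5,2)&(5,3)&(7,2)&(7,3)&(7,4)&(7,5)\\ \hline
\Lambda&\mu_4&G_8&\mu_3&G_4&G_{25}&G_{32}\\
d_i&4&8,12&3&4,6&6,9,12&12,18,24,30
\end{array}
\]
In each case $|\Lambda|=\prod d_i$ is prime to $p$. We need
Theorem~\ref{thm:OS} over the integers of an unramified $p$-adic field.

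Realize $\Lambda$ on an affine space $V$ over a finite unramified extension $W$
of $\Z_p$, and take the forms $\ell$ to be primitive. Since $p\nmid|\Lambda|$, the
representation remains absolutely irreducible modulo $p$, invariants commute
with base change, and subrepresentations for any subgroup lift to
characteristic zero. Hence the hyperplanes remain distinct modulo $p$ and have the same
stabilizers. By the Chevalley-Shephard-Todd theorem,
\[
R=W[V]^\Lambda=W[u_2,\dots,u_k],\qquad\deg u_i=d_i.
\]
In both characteristics $V\to\Spec R$ is \'etale off the hyperplanes and tamely
ramified of index $m$ along them. Note that $\deg\varepsilon=(k-1)d_k$ is
prime to $p$.

\begin{lem}\label{lem:der}
No non-zero homogeneous $\bar\F_p$-derivation of $R\otimes_W\bar\F_p$ of degree
at most zero annihilates $\varepsilon$.
\end{lem}
\begin{proof}
Such a derivation extends to an invariant rational vector field on
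$V_{\bar\F_p}$. It is regular off the hyperplanes. It is also regular at their
generic points, because it is tangent to the branch divisor and the
ramification is tame. So it is a polynomial vector field, with constant or
linear coefficients. By irreducibility it is a multiple of the Euler field,
which multiplies $\varepsilon$ by the unit $(k-1)d_k$.
\end{proof}

\begin{lem}\label{lem:monic}
The coefficient of $u_k^{k-1}$ in $\varepsilon$ is a unit of $W$.
\end{lem}
\begin{proof}
Over $\bar\Q_p\cong\mathbb{C}$, the locus $u_2=\dots=u_{k-1}=0$ in $V$ is one-dimensional
and equals the locus $c_2=\dots=c_{k-1}=0$. Choose a primitive integral vector $v$
in it. Then $c_k(v)\neq0$, so $\varepsilon(v)\neq0$ by Theorem~\ref{thm:OS}.

Let $\xi$ be a primitive $d_k$-th root of unity. All invariants take the same
values at $v$ and $\xi v$, so $gv=\xi v$ for some $g\in\Lambda$. The
$\xi$-eigenspace of $g$ lies in the above locus, and so it is the line through $v$.

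Suppose that a reflection $\sigma$ fixes the reduction of $v$. The group
generated by $g$ and $\sigma$ then preserves a line in characteristic $p$. This
lifts to a line on which $g$ acts by $\xi$ and $\sigma$ acts trivially. Thus
$\sigma v=v$, contradicting $\varepsilon(v)\neq0$. Therefore every $\ell(v)$ is a
unit. But $\varepsilon(v)$ is the coefficient in question multiplied by the
integral element $u_k(v)^{k-1}$.
\end{proof}

\begin{prop}\label{prop:intOS}
After a finite unramified extension of $W$, the invariants $c_i$ can be chosen
so that $R=W[c_2,\dots,c_k]$ and $\disc\phi$ is a unit multiple of
$\varepsilon$.
\end{prop}
\begin{proof}
Over $\bar\Q_p$ we have $c_i=\alpha_iu_i+g_i(u_2,\dots,u_{i-1})$ with
$\alpha_i\neq0$. Replacing each $c_i$ by $s^ic_i$ for a suitable $s$, we arrange that
$\alpha_k=1$. The coefficient of $c_k^{k-1}$ in $\disc\phi$ is $\pm k^k$, so
Lemma~\ref{lem:monic} shows that $\disc\phi=w\varepsilon$ with $w\in W^\times$.
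Let $W'$ be the ring of integers of a finite Galois extension of $W[1/p]$
containing all coefficients of the $c_i$, and put $R'=R\otimes_WW'$.

First we show that $c_i\in R'$. For an indeterminate $T$,
\[
\disc(\phi+T)=w\,\varepsilon(u_2,\dots,u_{k-1},u_k+T)\in R[T].
\]
Over $\bar\F_p$, a polynomial of the shape $\phi$ whose critical values all
vanish is $x^k$. Indeed, if it has $e$ distinct roots, then these account for exactly
$k-e$ of the $k-1$ roots of its derivative, so $e=1$. By the graded Nakayama
lemma, $\Z_p[c_2,\dots,c_k]$ is therefore finite over the subalgebra generated
by the coefficients of $\disc(\phi+T)$. Thus the $c_i$ are integral over the
normal ring $R'$ and belong to it.

Next suppose that some $\alpha_i$ is not a unit, and take the largest such $i$.
Over the residue field we can solve successively for homogeneous $h_j$ such that
$\partial/\partial u_i+\sum_{j>i}h_j\,\partial/\partial u_j$ annihilates
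$c_{i+1},\dots,c_k$. This derivation also annihilates $c_2,\dots,c_i$, and hence
$\varepsilon$. It has negative degree, contrary to Lemma~\ref{lem:der}. So
$R'=W'[c_2,\dots,c_k]$.

Finally let $\sigma$ lie in the inertia group of $W'/W$. The $W'$-linear
automorphism $\Phi$ of $R'$ given by $c_i\mapsto c_i^\sigma$ fixes $\varepsilon$
and is the identity modulo a uniformizer $\pi$. If $\Phi\neq1$, divide $\Phi-1$
by the largest possible power of $\pi$ and reduce. This gives a non-zero
derivation of degree zero annihilating $\varepsilon$, again contrary to
Lemma~\ref{lem:der}. So the $c_i$ are fixed by inertia.
\end{proof}

\section{Artin-Schreier towers and $K(1)$-local realization}\label{sec:K1}

In this section all spectra and smash products are $K(1)$-local. Let $L$ be the
$p$-complete Adams summand, let $g=1+p$, and write $L_*R=\pi_*(L\wedge R)$. For
each $R$ there is a fibre sequence
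\begin{equation}\label{eqn:K1}
R\lra L\wedge R\xrightarrow{\psi^g-1}L\wedge R.
\end{equation}
We recall some facts from~\cite{Hopkins}. The ring $\pi_0$ of an $E_\infty$ ring
spectrum has an operation $\theta$ such that $\psi(x)=x^p+p\theta(x)$ is a ring
homomorphism. By McClure's theorem, the free $E_\infty$ $L$-algebra on classes $x_i$ of
degree zero has homotopy $\T\{x_i\}[v_1^{\pm1}]$, where $\T\{x_i\}$ is the
$p$-complete polynomial ring on the $\theta^jx_i$ for $j\geq0$. There is a class
$\zeta\in\pi_{-1}S$ whose cofibre has $L_0$-basis $1,b$ with $\psi^gb=b+1$.

\begin{lem}\label{lem:torsor}
Let $R$ be an $E_\infty$ ring spectrum such that $L_*R=L_0R[v_1^{\pm1}]$ is
torsion-free. Let $Q\subseteq L_0R$ be a $p$-complete subring fixed by $\psi^g$.
Suppose that $\Spec L_0R/p\to\Spec Q/p$ is a pro-\'etale $\Z_p$-torsor, with
$1\in\Z_p$ acting by $\psi^g$. Then $\pi_*R=Q[u^{\pm1}]$ with $|u|=2n$.
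\end{lem}
\begin{proof}
By descent, $\psi^g-1$ is surjective on $L_0R/p$ with kernel $Q/p$. As $\psi^g$
fixes $v_1$ modulo $p$, the sequence~\eqref{eqn:K1} gives
$\pi_*(R/p)=Q/p[v_1^{\pm1}]$. Since $R$ is $p$-complete, $\pi_*R$ is torsion-free
and concentrated in degrees divisible by $2n$, and $v_1$ lifts to a unit. The
inclusion $Q\subseteq(L_0R)^{\psi^g}=\pi_0R$ is an isomorphism modulo $p$, hence
an isomorphism.
\end{proof}

\begin{prop}\label{prop:K1}
Let $B$ be a $K(1)$-local $E_\infty$ ring spectrum such that $\pi_{-1}B=0$ and
$\pi_0B$ is a $p$-complete polynomial ring $Q=\Z_p\langle t_1,\dots,t_d\rangle$.
Then there is a $K(1)$-local $E_\infty$ ring spectrum $K$ with
$\pi_*K=Q[u^{\pm1}]$, where $|u|=2n$, and an $E_\infty$ map $K\to B$ inducing the
identity on $\pi_0$.
\end{prop}
\begin{proof}
Form an $E_\infty$ ring spectrum $T$ from the sphere by coning off $\zeta$ and
freely adjoining classes $t_1,\dots,t_d$ of degree zero. Then
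$L_*T=\T\{b,t_i\}[v_1^{\pm1}]$, and $h=\psi(b)-b$ is fixed by $\psi^g$.

The scheme $\Spec\T\{b\}/p$ is the scheme of Witt vectors over $\F_p$. The map to
$\Spec\T\{h\}/p$ is Frobenius minus the identity, and $\psi^g$ is translation by
$1$. So this map is a $\Z_p$-torsor, built as a tower of Artin-Schreier
extensions. In particular $\T\{b,t_i\}/p$ is free over $\T\{h,t_i\}/p$, and
Lemma~\ref{lem:torsor} gives $\pi_0T=\T\{h,t_i\}$.

Since $\pi_{-1}B=0$, there is a map $T\to B$ sending each $t_i$ to $t_i$. Let
$q_0,q_1,\dots,q_d\in Q$ be the images of $h,\theta t_1,\dots,\theta t_d$. Regard $Q$
as a subring of $\pi_0T$ and put
\[
s_0=h-q_0,\qquad s_i=\theta t_i-q_i\quad(1\leq i\leq d).
\]
These classes map to zero in $\pi_0B$. So $T\to B$ extends over the $E_\infty$
ring spectrum $K$ obtained by coning them off.

Let $Q_j\subseteq\pi_0T$ be the closed subring generated by the $\theta^ah$ with $a<j$
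and the $\theta^at_i$ with $a\leq j$. Then $Q_0=Q$ and $\theta Q_j\subseteq Q_{j+1}$.
The addition formula for $\theta$ gives inductively
\[
\theta^js_0\in\theta^jh+Q_j,\qquad\theta^js_i\in\theta^{j+1}t_i+Q_j.
\]
Hence $\pi_0T$ is the $p$-complete polynomial algebra over $\T\{s_0,\dots,s_d\}$ on
$t_1,\dots,t_d$. It follows that $L\wedge T$ is the completion of a free module over
the free $E_\infty$ $L$-algebra on the $s_i$. Thus $L_*K$ is the completed base
change of $L_*T$ along the quotient map $\pi_0T\to Q$ which kills all
$\theta^js_i$. The torsor property is preserved by base change, and
Lemma~\ref{lem:torsor} completes the proof.
\end{proof}

\section{The stack of curves $y^n=f(x)$}\label{sec:stack}

Let $H=\G_a\rtimes\G_m$ be the group of substitutions
$(x,y)\mapsto(\lambda^nx+r,\lambda^py)$, and let $\cM=[\Spec A/H]$. We give $a_i$
weight $ni$ and write $\omega$ for the line bundle with
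$H^s(\cM,\omega^j)=\Ext_\Gamma^{s,2j}(A,A)$. We abbreviate
$\cF\otimes\omega^j$ to $\cF(j)$. Let
\[
\cU\subseteq\cX\subseteq\cP\subseteq\cM\otimes\Z_p
\]
be the open substacks where every root of $f$ has multiplicity at most $1$,
$p-2$ and $p-1$ respectively. In each fibre the complement of $\cX$ has
codimension $p-2\geq3$. The discriminant $\delta$ of $f$ has weight $pn^2$. Its
zero locus $\cD$ is reduced and irreducible in each fibre, and $\cU$ is the
complement of $\cD$.

Put $\cE=\cO_\cM[x]/(f)$. As a vector bundle, $\cE$ consists of the polynomials in $x$
of degree at most $n$. Its relative spectrum classifies polynomials with a
chosen root. Translating this root to zero identifies it with
$[\Spec A'/\G_m]$, where $A'=\Z_{(p)}[a_1,\dots,a_n]$. The preimage of $\cP$ is
the weighted projective stack with weights $n,2n,\dots,n^2$, whose sum is
$pn^2/2$. Therefore
\begin{equation}\label{eqn:cohE}
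\begin{gathered}
H^*(\cM,\cE(j))=A'_{2j},\qquad H^0(\cP,\cE(j))=A'_{2j}\otimes\Z_p,\\
H^s(\cP,\cE(j))=0\quad\text{for $s>0$, unless $s=n-1$ and $2j\leq-pn^2$.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:P}
$\cP$ is a smooth proper Deligne-Mumford stack over $\Z_p$ of relative dimension
$n-1$, with canonical bundle $\omega^{-n^2(p+2)/2}$. The only point of $\cP_0$
whose automorphism group has order divisible by $p$ is the point $z$ given by
$f=x^p-x$. Its automorphism group $G$ has order $pn^2$.
\end{lem}
\begin{proof}
An automorphism permutes at least two distinct roots, so stabilizers are
finite. In characteristic $p$ an infinitesimal automorphism gives a relation
$(\lambda'x+r')f'(x)=0$ with $(\lambda',r')\neq0$. Then $f=x^p+a_p$, which is
excluded. So $\cP$ is a Deligne-Mumford stack. It is proper because it has affine diagonal and a
finite surjection from a weighted projective stack. The forms $da_i$ have
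weights $ni$, and the cotangent space of $H$ has weights $0$ and $n$. So the
canonical bundle is $\omega$ to the power $n-n(1+\dots+p)=-n^2(p+2)/2$.

An element of order $p$ in $H(\bar\F_p)$ is a translation. If $f$ is invariant under
translation by $r\neq0$, then $f=x^p-r^nx+a_p$, which is equivalent to $x^p-x$.
The automorphisms of the latter are given by $r\in\F_p$ and $\lambda^{n^2}=1$.
\end{proof}

Over $\cU$, the plane curve $C$ with affine equation $y^n=f(x)$ is smooth and
has a single point at infinity, with local coordinate $t=x/y$. Its
differentials have the basis $x^idx/y^j$ with $0\leq i<j<n$. The central
subgroup $\mu_n\subseteq H$ acts by scaling $y$, and this splits the
$p$-divisible group of the Jacobian into eigenspaces. Let $\G$ be the summand
belonging to $j=1$. Then $\omega_\G$ is spanned by
\begin{equation}\label{eqn:diff}
\varpi=-\frac{dx}{ny}=(1+a_1t^n+\cdots)\,dt,
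\end{equation}
while $\omega_{\G^\vee}$ has the basis $x^idx/y^{n-1}$ with $0\leq i\leq n-2$. So $\G$
has dimension one and height $n$. The following is essentially
in~\cite{GM}.

\begin{lem}\label{lem:FG}
The formal group law with logarithm $\int\varpi$ is defined over $A$. It descends to a
formal group $F$ on $\cM$ with invariant differentials $\omega$ and with
$v_1\equiv a_1\bmod p$. Over $\hat\cU$ we have $F\cong\G^\circ$.
\end{lem}
\begin{proof}
Work over the $p$-completion of $A[\delta^{-1}]$. Compose the Abel-Jacobi map
based at infinity with the projection of the formal Jacobian onto $\G^\circ$. The
invariant differential pulls back to $\varpi$, so this map identifies the
formal neighbourhood of infinity with $\G^\circ$. Hence the coefficients of the
formal group law lie in the completion of $A[\delta^{-1}]$. They also lie in
$A\otimes\Q$, and so in $A$, because $\delta$ is not a zero divisor modulo $p$.

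The substitutions in $H$ change $t$ by integral power series and rescale
$\varpi$ by $\lambda^{-1}$, so they are isomorphisms of formal group laws. The
value of $v_1$ follows from~\eqref{eqn:diff}.
\end{proof}

For later use, note that translation by $r$ acts by
\begin{equation}\label{eqn:transl}
t\longmapsto t+r/y=t+rt^p+\cdots.
\end{equation}

\begin{lem}\label{lem:KS}
The Kodaira-Spencer map of $\G$ is an isomorphism over $\cU_0$. In characteristic
zero, the local monodromy of the Tate module of $\G$ around the generic point of
$\cD$ has order $m$.
\end{lem}
\begin{proof}
The stack $\cU$ is a $\mu_n$-gerbe over the moduli stack of projective lines with one marked
point and $p$ further unordered points. Its cotangent space therefore consists of the
quadratic differentials with at most simple poles at infinity and at the roots of $f$. These
have the basis $x^idx^2/f$ with $0\leq i\leq n-2$. For a Jacobian, the
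Kodaira-Spencer map is given by multiplication of differentials~\cite{OoSt}.
Since
\[
\frac{dx}{y}\cdot\frac{x^idx}{y^{n-1}}=\frac{x^idx^2}{f},
\]
the first claim follows.

A small loop around $\cD$ is a half twist of two roots. On the relevant
eigenspace of $H^1(C)$ it acts by the Burau representation, as a complex
reflection whose non-trivial eigenvalue is $-\xi$ for a primitive $n$-th root of
unity $\xi$~\cite{McM}. This eigenvalue has order $4$ if $n=4$ and order $3$ if $n=6$.
\end{proof}

For a spectrum $Z$ with even cells, let $\cF(Z)$ be the pullback to $\cM$ of the
sheaf on the moduli stack of formal groups defined by $MU_*Z$. Put
\[
\cA_{2j}=H^0(\cM,\cF(MU)(j)).
\]
The comodule algebra $\cA_*$ classifies a curve together with a coordinate
$t+b_1t^2+\cdots$ on $F$. By~\eqref{eqn:transl} there is a unique translation
making $b_n$ zero, so
\[
\cA_*\cong A[b_i:i\geq1,\ i\neq n].
\]
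In particular $\cM$ is affine over the moduli stack of formal groups. For
finite $Z$ with even cells this gives
\begin{equation}\label{eqn:change}
\Ext^{s,2j}_{MU_*MU}(MU_*,\cA_*\otimes_{MU_*}MU_*Z)=H^s(\cM,\cF(Z)(j)).
\end{equation}

Let $C\alpha_1$ be the cofibre of $\alpha_1\in\pi_{2n-1}S_{(p)}$. Let $Y$ be the
summand of $(C\alpha_1)^{\wedge n}$ split off by the symmetrizing idempotent in
$\Z_{(p)}[\Sigma_n]$. It has one cell in each of the dimensions
$0,2n,\dots,2n^2$.

\begin{lem}\label{lem:Y}
There is an isomorphism $\cF(Y)\cong\cE$.
\end{lem}
\begin{proof}
The sheaf $\cF(C\alpha_1)$ is an extension of $\omega^{-n}$ by $\cO$. Up to a unit,
its class is the Bockstein of $v_1$. Since $v_1\equiv a_1$ and
$\eta_Ra_1=a_1+pr$, this class is represented by $r$. So $\cF(C\alpha_1)$ is the
bundle of polynomials of degree at most one, and its $n$-th symmetric power is $\cE$.
\end{proof}

\section{The $p$-divisible group along the discriminant}\label{sec:disc}

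The group $\G$ does not extend over $\cX$, because its monodromy around $\cD$ is
non-trivial. We now pass to an orbifold which removes this monodromy. In this
section we may replace $\cX$ by an open neighbourhood of $\cX_0$, which does not
change $\hat\cX$.

\begin{prop}\label{prop:orbifold}
There are a separated Deligne-Mumford stack $\cS$, smooth over $\Z_p$, and a map
$\rho\colon\cS\to\cX$ with the following properties.
\begin{enumerate}
\item[(a)]
$\rho$ is an isomorphism over $\cU$. \'Etale locally on $\cX$ it has the form
$[\tilde U/\Lambda]\to\tilde U/\Lambda$ with $|\Lambda|$ prime to $p$.
\item[(b)]
$\rho^*\cD=m\tilde\cD$ for a Cartier divisor $\tilde\cD$ which is reduced and
irreducible in each fibre.
\end{enumerate}
\end{prop}
\begin{proof}
Take a closed point of $\cX_0$, represented over a finite field by
$f=\prod_i(x-z_i)^{k_i}$ with distinct $z_i$. Multiplication of monic polynomials
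of degrees $k_i$ is \'etale at this factorization. Near it, $\delta$ is a unit times
the product of the discriminants of the factors. Each $k_i$ is prime to $p$,
so we can translate each factor to have root sum zero. This defines a smooth map
to $\prod_i\mathbb{A}^{k_i-1}$, from an \'etale neighbourhood of $f$.

The $H$-orbit of $f$ maps to the origin, since $H$ preserves multiplicities. So
a sufficiently small smooth slice $U$ through $f$, transverse to the orbit, is
\'etale over $\cX$ and smooth over $\prod_i\mathbb{A}^{k_i-1}$. After an unramified
extension of scalars, pull back to $U$ the product of the covers
$V\to\mathbb{A}^{k_i-1}$ of Proposition~\ref{prop:intOS}, for $k_i\geq2$. We obtain
a finite flat cover $\tilde U\to U=\tilde U/\Lambda$, where $\tilde U$ is smooth over
$\Z_p$ and $|\Lambda|$ is prime to $p$. It is \'etale off $\cD$, and $\cD$ pulls
back to $m$ times a divisor with reduced fibres.

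Given two such charts, the normalization of $\tilde U\times_\cX\tilde U'$ is \'etale
over each factor in codimension one, by Abhyankar's lemma. By purity of the
branch locus it is \'etale everywhere. As in~\cite[proposition 2.8]{Vistoli}, these
normalizations form an \'etale groupoid, and we let $\cS$ be the quotient.
The normalization of $\tilde U\times_U\tilde U$ is $\Lambda\times\tilde U$, so
$\cS\times_\cX U=[\tilde U/\Lambda]$. This proves (a) and separatedness. Since $\rho$
is a homeomorphism, (b) follows from the irreducibility of the fibres of $\cD$.
\end{proof}

By (a), $\rho_*\cO_\cS=\cO_\cX$ and the higher direct images vanish. The same holds
modulo each power of $p$.

\begin{prop}\label{prop:extend}
The $p$-divisible group $\G$ extends from $\cU$ to $\cS$.
\end{prop}
\begin{proof}
On the generic fibre of a chart $\tilde U$, the Tate module is unramified in
codimension one, by Lemma~\ref{lem:KS} and Proposition~\ref{prop:orbifold}(b).
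Purity of the branch locus extends it to the whole generic fibre. Now $\G$ is
defined on the generic fibre and on the complement of $\tilde\cD$, which
contains the generic points of $\tilde U_0$. By the purity theorem for
$p$-divisible groups it extends to $\tilde U$. Isomorphisms extend uniquely
at both steps, by normality and by Hartogs' principle. So the extensions
descend to $\cS$.
\end{proof}

The extension again has dimension one and height $n$, and we still call it $\G$.

\begin{thm}\label{thm:versal}
The Kodaira-Spencer map of $\G$ is an isomorphism over $\cS_0$. The isomorphism
$\G^\circ\cong\rho^*F$ over $\hat\cU$ extends to $\hat\cS$.
\end{thm}
\begin{proof}
We first work on $\cS_0$ and write $\omega$ for $\rho^*\omega$. The isomorphism
$\omega_\G\cong\omega$ over $\cU_0$ gives $\omega_\G=\omega\otimes\cO(\nu\tilde\cD)$ for
some $\nu\in\Z$. The Hasse invariant of $\G$ is a regular section of
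$\omega_\G^n$. Over $\cU_0$ it equals $a_1$, which does not vanish at the generic
point of $\cD_0$. Hence $\nu\geq0$.

Let $\cH$ be the de Rham realization of $\G$. Its Hodge filtration has quotients
$\omega_\G$ and $\omega_{\G^\vee}^*$. Its conjugate filtration has as quotients the
Frobenius pullbacks of these bundles~\cite{BBM}. So
$\det\cH\cong(\det\cH)^p$, and $(\det\cH)^n$ is trivial.

Let $\cK$ be the canonical bundle of $\cS_0$. We have
$\cO(m\tilde\cD)=\omega^{pn^2}$. The Riemann-Hurwitz formula and Lemma~\ref{lem:P}
show that $\cK^m$ is $\omega$ to the power
\[
-\frac{mn^2(p+2)}2+(m-1)pn^2
=mn^2\Big(\frac p2-\frac pm-1\Big)
=mn^2\Big(\frac pn-1\Big)=mn,
\]
where we have used~\eqref{eqn:m}.

Since $\omega_{\G^\vee}$ has rank $n-1$ and determinant
$\omega_\G\otimes(\det\cH)^{-1}$, the determinant of the Kodaira-Spencer map is a
section of
\[
\cK\otimes\omega_\G^{-n}\otimes\det\cH.
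\]
By Lemma~\ref{lem:KS} its divisor is $e\tilde\cD$ for some $e\geq0$. Taking
$mn$-th powers, we find that
$\cO(emn\tilde\cD)\cong\cO(-\nu mn^2\tilde\cD)$. Thus $\omega^{(e+\nu n)pn^3}$ is
trivial on $\cS_0$. A trivialization and its inverse descend to $\cX_0$, and then extend to
$\cM_0$ by Hartogs' principle. They give a unit of $A/p$ of weight $(e+\nu n)pn^3$.
Such a unit has weight zero, so $e=\nu=0$. This proves the first assertion.

As $\nu=0$, both $\G^\circ$ and $\rho^*F$ have height one wherever $a_1\neq0$. On
this locus the scheme of isomorphisms between them is, modulo each $p^k$, a limit
of finite \'etale covers. Since $\cS_0$ is normal, the given section over a dense
open subset extends. The isomorphism is now defined away from
$\tilde\cD\cap\{a_1=0\}$, which has codimension two in $\cS_0$. In local
coordinates, its coefficients and those of its inverse extend modulo each $p^k$
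by Hartogs' principle.
\end{proof}

\section{$E_\infty$ structures over the proper stack}\label{sec:sheaf}

\begin{thm}\label{thm:sheaf}
There is an \'etale sheaf $\Ot$ of $E_\infty$ ring spectra on $\hat\cP$ whose value on
an affine $U$ is even and weakly periodic, with $\pi_{2j}=\omega^j(U)$ and with formal group
naturally isomorphic to $F$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:versal}, Lurie's theorem gives a sheaf on $\hat\cS$ with formal
group $\rho^*F$. Push it forward to $\hat\cX$. The higher direct images of
$\rho^*\omega^j$ vanish and $\rho_*\rho^*\omega^j=\omega^j$, so the result is even and
has the stated homotopy. The isomorphism of formal groups descends as well,
because its coefficients are invariant on each chart. This defines $\Ot$ on
$\hat\cX$.

Let $\cV\subseteq\hat\cP$ be the open substack where $a_1$ is invertible. Over a
ring in which $p$ is nilpotent and $a_1$ is a unit, Hensel's lemma gives a unique
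solution of
\[
\eta_Ra_2=a_2+na_1r+\binom p2r^2=0.
\]
So we can normalize $a_2=0$, and we find that
\[
\cV=\Spf Q\times B\mu_n,\qquad
Q=\Z_p\langle a_3/a_1^3,\dots,a_p/a_1^p\rangle,\qquad
\bigoplus_jH^0(\cV,\omega^j)=Q[a_1^{\pm1}].
\]
The complement of $\hat\cX$ in $\hat\cP$ is the single point
$c$ given by $f=x^n(x+1)$. It is the origin of $\cV$.

Put $B=\Ot(\cV-\{c\})$. This is $K(1)$-local, being a limit of $p$-complete
complex orientable ring spectra in which $v_1$ is a unit. The ring $Q$ has $n-1\geq3$
variables. So $H^s(\cV-\{c\},\omega^j)$ vanishes unless $n$ divides $j$ and $s$ is $0$
or $n-2$, and the part with $s=0$ is $Q[a_1^{\pm1}]$. Since $n-2$ is even, the descent
spectral sequence collapses. Therefore $\pi_{-1}B=0$, and the subring of $\pi_*B$ in
degrees divisible by $2n$ is $Q[a_1^{\pm1}]$.
Proposition~\ref{prop:K1} provides an $E_\infty$ map $K\to B$ which identifies
$\pi_*K$ with this subring.

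Consider the affine \'etale maps $U\to\cV$ which lift to $\Spf Q$. They generate the
topology, and for each of them
\[
\bigoplus_j\omega^j(U)\cong\cO(U)[w^{\pm1}],\qquad w^n=a_1,\quad|w|=2.
\]
This is the $p$-completion of a graded \'etale $\pi_*K$-algebra. By \'etale rigidity
it is the homotopy of a $p$-complete $K$-algebra, functorially in $U$. These algebras
satisfy descent because their homotopy groups do, and so they define a sheaf on $\cV$.

If $U$ avoids $c$, the ring spectrum $\Ot(U)$ constructed before is a $K$-algebra
by way of $B$, and it has the same homotopy. \'Etale rigidity therefore gives a
canonical equivalence between the two sheaves on $\cV-\{c\}$, and we glue them.
The isomorphism of formal groups extends across $c$ by Hartogs' principle.
\end{proof}

Write $Eo$ for the $E_\infty$ ring spectrum of global sections of $\Ot$. For a finite
$p$-local spectrum $Z$ with even cells, an affine \'etale cover gives a spectral sequence
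\begin{equation}\label{eqn:DSS}
\EE_2^{s,2j}=H^s(\cP,\cF(Z)(j))\Longrightarrow\pi_{2j-s}(Eo\wedge Z).
\end{equation}
Here properness allows us to replace $\hat\cP$ by $\cP$. It also shows that each
term is a finitely generated $\Z_p$-module, so the spectral sequence converges
completely. We call $s$ the filtration and $2j-s$ the stem.

\section{The homotopy groups in negative degrees}\label{sec:gap}

We compare~\eqref{eqn:DSS} for $Z=S$ with the spectral sequence for $EO_n$.

By~\eqref{eqn:transl} and the action on $\omega$, the group $G$ of Lemma~\ref{lem:P}
acts faithfully on the formal group at $z$. Its height is at most $n$. It is also divisible
by $n$, since the endomorphism algebra contains $\Q_p(\zeta_p)$. So $\G$ is connected at
$z$. By Lemma~\ref{lem:KS}, the completed strict local ring of $\cP$ at $z$ is the
Lubin-Tate ring $E_0$.

\'Etale locally on its coarse moduli space, $\cP$ has the form $[U/G]$ near $z$, with $U$
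affine and with a fixed point over $z$~\cite[lemma 2.2.3]{AV}. Complete $\Ot(\hat U)$ at
this point and extend the residue field to $\bar\F_p$. By the Goerss-Hopkins-Miller
theorem~\cite{GH}, the result is $E$ with its usual action of $G$. Thus we obtain an
$E_\infty$ map
\begin{equation}\label{eqn:toEO}
Eo\lra E^{hG}=EO_n
\end{equation}
and a map of spectral sequences $\EE_r\otimes_{\Z_p}W(\bar\F_p)\to\EE'_r$, where
$\EE'_2=H^*(G;E_*)$.

\begin{lem}\label{lem:compare}
The map $H^s(\cP,\omega^j)\otimes_{\Z_p}W(\bar\F_p)\to H^s(G;E_{2j})$ is an isomorphism
for $s\geq1$ and $2j>-pn^2-2n^2$.
\end{lem}
\begin{proof}
Let $\gamma\colon\cP\to P$ be the coarse moduli space. For $s>0$, Lemma~\ref{lem:P}
shows that the coherent sheaf $R^s\gamma_*\omega^j$ is supported at the
$\F_p$-point $\gamma(z)$. By flat base change, its stalk tensored with $W(\bar\F_p)$ is
$H^s(G;E_{2j})$. The space $P$ is proper over $\Z_p$ with fibres of dimension $n-1$, so its
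coherent cohomology vanishes above degree $n-1$. The Leray spectral sequence now
proves the assertion for $s\geq n$ and all $j$.

Differentiation with respect to $x$, followed by extraction of the coefficient of
$x^n$, gives an exact sequence
\[
0\to\omega^{j+pn}\lra\cE(j+pn)\xrightarrow{d/dx}\cE(j+n^2)\lra\omega^j\to0.
\]
Its connecting map $H^s(\omega^j)\to H^{s+2}(\omega^{j+pn})$ is an isomorphism for
$s\geq1$ whenever the two middle sheaves have no higher cohomology. Over $\cP$ this holds
for $2j>-pn^2-2n^2$, by~\eqref{eqn:cohE}. For $G$ acting on $E_0$ it holds for all $j$. Indeed the
Sylow $p$-subgroup permutes the roots of $x^p-x$ simply transitively, so $\cE$ pulls
back to an induced module for this subgroup. Iterating the connecting map reduces the
assertion to the case $s\geq n$.
\end{proof}

\begin{thm}\label{thm:gap}
We have $\pi_iEo=0$ for $-pn^2\leq i<0$.
\end{thm}
\begin{proof}
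By the Hopkins-Miller calculation, the positive filtration part of $\EE'_{2n^2+2}$ has
the basis
\[
\beta^k\Delta^{pl}\quad(1\leq k\leq n^2),\qquad
\alpha\beta^k\Delta^l\quad(0\leq k<n,\ l\not\equiv-1\bmod p).
\]
The classes with $l\geq0$ lie in positive stems. Among the others, the highest in
each family are $\beta^{n^2}\Delta^{-p}$ and $\alpha\beta^{n-1}\Delta^{-2}$. Their stems are
$-2pn^2-2n^2$ and $-2pn^2-2pn+1$. So $\EE'_{2n^2+2}$ vanishes in positive filtration in the
stems $-2pn^2\leq i\leq0$. Moreover, in stems with $|i|<2pn^2$ the zero line of $\EE'_2$ is
spanned by transfers and scalars, and so it supports no differentials.

We claim that $\EE_r\otimes W(\bar\F_p)\to\EE'_r$ is an isomorphism in positive filtration
in the stems $i$ satisfying
\[
-pn^2-2n^2+(r-2)\leq i\leq2pn^2-1-(r-2).
\]
For $r=2$ this follows from Lemma~\ref{lem:compare}. Suppose that it holds for $r$, and
that $i$ lies in the range for $r+1$. The stems $i-1$, $i$ and $i+1$ lie in the range
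for $r$. Hence the differentials $d_r$ between their positive filtration parts
correspond. A differential from the zero line into stem $i$ vanishes in $\EE'_r$, and so it
vanishes in $\EE_r$ by injectivity at its target. This proves the claim.

Taking $r=2n^2+2$, we see that $\EE_r$ vanishes in positive filtration for
$-pn^2\leq i\leq0$. The zero line vanishes in negative stems, since
$H^0(\cP,\omega^j)\subseteq H^0(\cP,\cE(j))=0$ for $j<0$.
\end{proof}

Theorems~\ref{thm:sheaf} and~\ref{thm:gap} together prove the second theorem of the
Introduction.

\section{Applications to connective higher real $K$-theory}\label{sec:eo}

Let $e=\tau_{\geq0}Eo$, with the $E_\infty$ structure which it inherits as a connective
cover.

\begin{prop}\label{prop:MUe}
There is an isomorphism of comodule algebras $MU_*e\cong\cA_*\otimes\Z_p$.
\end{prop}
\begin{proof}
For finite $Z$ with even cells, the edge homomorphism of~\eqref{eqn:DSS} gives a natural
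multiplicative map
\[
\eta_Z\colon\pi_{2j}(e\wedge Z)\lra H^0(\cP,\cF(Z)(j)).
\]
By passage to colimits it is defined for all $Z$ with even cells.

By Theorem~\ref{thm:gap}, the homotopy of $Eo/e$ lies in degrees below $-pn^2$. The top
cell of $Y$ has dimension $2n^2$, so the homotopy of $(Eo/e)\wedge Y$ lies in degrees
below $-1$. Thus $e\wedge Y$ is the connective cover of $Eo\wedge Y$. By
Lemma~\ref{lem:Y} and~\eqref{eqn:cohE}, the spectral sequence for $Eo\wedge Y$ consists
of a zero line in non-negative weights and a line $s=n-1$ in negative weights. It
collapses, since differentials raise the weight. Hence $\pi_*(e\wedge Y)$ is even and
$\eta_Y$ is an isomorphism.

We now use induction on the cells of a finite $Z$ with even cells. Attaching a cell gives a short
exact sequence of the even groups $\pi_*(e\wedge Y\wedge-)$. It maps to the
corresponding left exact sequence of groups $H^0$. The five lemma shows that
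$\eta_{Y\wedge Z}$ is an isomorphism. Passing to the colimit, the same holds for
$Z=MU_{(p)}$.

Since $Y\wedge MU_{(p)}$ is a free $MU_{(p)}$-module, $MU_{(p)}$ is a retract of it. So
$MU_*e$ is even and $\eta_{MU}$ is an isomorphism. By Hartogs' principle its target is
$\cA_*\otimes\Z_p$. It respects the coactions by naturality for
$MU\to MU\wedge MU$.
\end{proof}

It remains to supply the rational part. We can now prove the main theorem.

\begin{thm}\label{thm:eo}
There is a connective $p$-local $E_\infty$ ring spectrum $eo_n$ with
$MU_*eo_n\cong\cA_*$ as comodule algebras. Its Adams-Novikov $\EE_2$-term is
$\Ext_\Gamma(A,A)$, we have $\pi_*(eo_n\wedge Y)\cong\Z_{(p)}[a_1,\dots,a_n]$, and there is
an $E_\infty$ map $eo_n\to EO_n$.
\end{thm}
\begin{proof}
Define $c_i\in A\otimes\Q$ by $f(x-a_1/p)=x^p+c_2x^{p-2}+\dots+c_p$. The primitives in
$\cA_*\otimes\Q$ form the polynomial ring $\Q[c_2,\dots,c_p]$. So
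Proposition~\ref{prop:MUe} gives $\pi_*e\otimes\Q=\Q_p[c_2,\dots,c_p]$.

Let $R$ be the free rational $E_\infty$ ring spectrum on classes $c_2,\dots,c_p$, with
its map to $e_\Q$, and define
\[
eo_n=e\times_{e_\Q}R.
\]
This is connective, because $\Z_p\oplus\Q\to\Q_p$ is surjective. A rational comodule is
extended from its primitives, so $MU_*R\to MU_*e_\Q$ is the inclusion of $\cA_*\otimes\Q$ in
$\cA_*\otimes\Q_p$. Each $\cA_{2j}$ is a finite free $\Z_{(p)}$-module. The
Mayer-Vietoris sequence therefore yields
\[
MU_*eo_n=(\cA_*\otimes\Z_p)\cap(\cA_*\otimes\Q)=\cA_*.
\]

Now~\eqref{eqn:change} with $Z=S$ identifies the Adams-Novikov $\EE_2$-term. For $Z=Y$,
Lemma~\ref{lem:Y} and~\eqref{eqn:cohE} show that the $\EE_2$-term is $A'$, concentrated
on the zero line. The spectral sequence converges since $eo_n\wedge Y$ is connective, so
$\pi_*(eo_n\wedge Y)\cong A'$. The required map is the composite of
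$eo_n\to e\to Eo$ with~\eqref{eqn:toEO}.
\end{proof}

\begin{rem}
For $p\geq11$ the number $m$ defined by~\eqref{eqn:m} lies strictly between $2$ and $3$.
Its integrality is Mostow's half-integrality condition~\cite{Mostow} for this family, and
it is essential in Proposition~\ref{prop:orbifold} and Theorem~\ref{thm:versal}. Our
argument therefore stops at $p=7$, and we make no claim about larger primes.
Nor do we claim that the $E_\infty$ structure on $eo_n$ is unique.
\end{rem}

\end{document}
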